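# The Bohigas–Giannoni–Schmit conjecture for dense quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kirchhoff Laplacian on a large complete metric graph, with rationally independent and comparable edge lengths, has the local spectral statistics of the GOE. A magnetic field that breaks time-reversal symmetry macroscopically changes them to those of the GUE. The same holds for every sequence of dense expanders. The graph, the lengths and the fluxes are deterministic, and the only average is over the energy. We obtain convergence of the point process, of all correlation functions and of the spacing distribution.

## 1. Introduction

Let $(V,E)$ be a simple graph with edge lengths $\ell_e$ and total length $L$. Consider the magnetic Laplacian $-(d/dx-i\mathcal A)^2$ with Kirchhoff conditions: functions are continuous, and the outgoing covariant derivatives sum to zero at each vertex. Write its eigenvalues as $k_1^2\le k_2^2\le\cdots$, with $k_j\ge0$.

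Kostrykin and Schrader [KS] showed that, up to unitary equivalence, this operator depends on $\mathcal A$ only through the fluxes through cycles, modulo $2\pi$. We determine how the fluxes govern the spectrum on the scale of the mean spacing $\pi/L$.

Put $\omega_{uv}=\exp(-i\int_u^v\mathcal A)$ and
$$\mathsf P_{uv}=\frac{1_{u\sim v}}{\deg u},\qquad \mathsf P^{(2)}_{uv}=\omega_{uv}^2\mathsf P_{uv}.$$
Both matrices have real spectrum. On a connected graph, the largest eigenvalue of $\mathsf P^{(2)}$ equals $1$ exactly when all fluxes lie in $\pi\mathbb Z$. This is the time-reversal invariant case.

Fix $\kappa>0$. We consider a sequence of graphs with $n\to\infty$ vertices such that:

* **(A1)** all degrees are at least $\kappa n$, and the second largest eigenvalue of $\mathsf P$ is at most $1-\kappa$;
* **(A2)** the lengths are rationally independent, and $\min\ell_e\ge\kappa\max\ell_e$;
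* **(A3)** either all fluxes lie in $\pi\mathbb Z$ (case $\beta=1$), or the largest eigenvalue of $\mathsf P^{(2)}$ is at most $1-\kappa$ (case $\beta=2$).

Let $\mathrm{Sine}_\beta$ be the bulk limit, with intensity one, of the GOE ($\beta=1$) or GUE ($\beta=2$). It is a simple, stationary, reflection-invariant point process. It is also the limit of the eigenangles, multiplied by $m/2\pi$, of the $m\times m$ circular ensemble COE or CUE [M].

**Theorem.** *Assume (A1)–(A3). Let $k$ be uniform in $[0,T]$ and put $x_j=L(k_j-k)/\pi$. Let $T\to\infty$ and then $n\to\infty$.*

1. *The point process $\sum_j\delta_{x_j}$ converges in law, for the vague topology, to $\mathrm{Sine}_\beta$.*
2. *For every $p\ge1$ and $f\in C_c(\mathbb R^p)$, the mean of $\sum f(x_{j_1},\dots,x_{j_p})$, summed over distinct indices, converges to its value for $\mathrm{Sine}_\beta$.*
3. *For $f\in C_c([0,\infty))$,*
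$$\lim_{n\to\infty}\lim_{N\to\infty}\frac1N\sum_{j\le N}f\Big(\frac L\pi(k_{j+1}-k_j)\Big)$$
*is the integral of $f$ against the Gaudin–Mehta spacing law of $\mathrm{Sine}_\beta$.*

Condition (A1) holds for complete graphs, for balanced complete bipartite graphs, and for asymptotically almost every graph on $n$ vertices.

For an explicit example, give the $j$-th edge of $K_n$ the length $1+\{\sqrt{p_j}\}$, where $p_j$ is the $j$-th prime. Without a field the statistics are GOE. With $\omega_{uv}=e^{i\alpha}$ for $u<v$ and a fixed $\alpha\notin\pi\mathbb Z$, they are GUE.

More generally, $K_n$ is in the case $\beta=2$ whenever the mean of $\sin^2(\text{flux})$ over triangles is bounded below. Indeed, a normalized eigenvector $f$ of $\mathsf P^{(2)}$ with eigenvalue $1-o(1)$ has asymptotically constant modulus and satisfies $\omega_{uv}^2=f_u/f_v+o(1)$ for most pairs.

### Previous work

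Bohigas, Giannoni and Schmit [BGS] conjectured that individual chaotic quantum systems have random matrix statistics. Kottos and Smilansky [KoS] introduced quantum graphs as a model for this problem. They observed GOE and GUE statistics numerically on complete graphs. Tanner [T] conjectured universality under a mixing condition. Some hypothesis is needed, since star graphs are not universal [BK].

Gnutzmann and Altland [GA] and Pluhař and Weidenmüller [PW] derived universality by supersymmetric methods, at the level of rigor of theoretical physics. The closest rigorous result I know is that of Maltsev and Osman [MO], who describe the deterministic problem as open. They obtain the GOE/GUE variance of smooth linear statistics for two *random* ensembles of quantum graphs, on windows containing many more than $|E|^{2/3}$ levels.

For related random matrices, bulk universality is known for Lévy matrices in suitable energy ranges [ALY]. It was recently proved for random regular graphs of fixed degree [O, HHW]. These results concern different operators and are not used here.

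To my knowledge, the theorem is the first proof of the conjecture for deterministic Kirchhoff graphs. It gives no rate of convergence, and it does not cover sparse graphs or the GOE–GUE crossover.

### Method

The energy average makes the edge phases independent (§2). We prove delocalization down to the scale of the level spacing (§4). It follows that a graph opened through many Gaussian channels has a slowly varying scattering matrix. Closing these channels with an independent circular ensemble then produces the sine process (§5). Finally, the channels and the circular ensemble can be simulated inside the graph, by prescribing the phases near a randomly placed finite forest. This changes the law of the phases by $o(1)$ in total variation (§6).

Several ingredients are borrowed:

* The torus reduction is due to Barra and Gaspard [BG].
* Lemma 2 is the analyticity–ergodicity principle of [MPS].
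* The cavity equation goes back to [AAT], and the instability of its real solutions is a form of the resonant delocalization of Aizenman and Warzel [AW].
* The Cayley transform of the circular ensemble was used in scattering theory by Brouwer [B].

We write $X=O_P(Y)$ if $X/Y$ is tight, and $X=o_P(Y)$ if $X/Y\to0$ in probability. For matrices, $\operatorname{Re}M=(M+M^*)/2$ and $\operatorname{Im}M=(M-M^*)/2i$. A Herglotz function is a holomorphic function on the upper half-plane $\mathbb C_+$ with nonnegative imaginary part. For $\beta=1$ we choose a gauge with $\omega_{uv}=\pm1$.

## 2. Reduction to independent phases

For $\theta\in\mathbb C^E$ define, on functions of directed edges,
$$(W\psi)_{uv}=e^{i\theta_{uv}}\omega_{uv}\psi_{vu}.$$
Let $(\iota f)_{uv}=f_u$, let $D$ be the degree matrix, and put
$$\Pi=\iota D^{-1}\iota^*,\qquad U=(2\Pi-1)W,\qquad Z(\theta)=\det(1-U).$$
The positive $k_j$ are the positive zeros of $Z(k\ell)$, with multiplicity [KoS, BGn].

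Put $a_e=\pi\ell_e/L$. For real $\theta$, all zeros of $z\mapsto Z(\theta+za)$ are real. Let $\mathcal P_\theta$ be their counting measure. By Hurwitz's theorem it depends continuously on $\theta$. By Weyl equidistribution, the energy average of a continuous functional of $\sum\delta_{x_j}$ converges to its expectation at $\mathcal P_\theta$, where **the $\theta_e$ are independent and uniform modulo $2\pi$**. For part 3 the functional is $\sum_j\phi(x_j)f(x_{j+1}-x_j)$, with $\phi\in C_c$ and $\int\phi=1$.

**Lemma 1.** *The process $\mathcal P_\theta$ has intensity one. Its counts in bounded intervals have all moments bounded uniformly in $n$.*

*Proof.* Let $\Pi_e$ project onto the two orientations of $e$, and put $F_e=\operatorname{Tr}\Pi_e(1+U)(1-U)^{-1}$. Then
$$-\frac d{dz}\log\big(e^{-i\pi z}Z(\theta+za)\big)=\frac i2\sum_ea_eF_e(\theta+za).$$
This is a meromorphic Herglotz function, real on $\mathbb R$ and bounded at $i\infty$. Hence
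$$\mathcal N:=\int\frac{d\mathcal P_\theta(x)}{1+x^2}=\frac12\sum_ea_e\operatorname{Re}F_e(\theta+ia).$$
Here $\operatorname{Re}F_e\ge0$, and its mean over $\theta_e$ is $2$ by the mean value property. So $\mathbb E\mathcal N=\pi$, and stationarity gives intensity one.

For $z\in\mathbb C_+$, $Z$ is a polynomial of degree at most two in $e^{i(\theta_e+za_e)}$, without zeros in the open unit disc. Resampling $\theta_e$ therefore changes the harmonic function $\arg Z(\theta+za)$ by at most $2\pi$. The gradient estimate at $z=i$ shows that $\mathcal N$ changes by at most an absolute constant $C$. Thus $\mathbb E\mathcal N^{p+1}\le\pi\mathbb E(\mathcal N+C)^p$, and induction on $p$ finishes the proof. ∎

The whole theorem is now reduced to
$$\mathcal P_\theta\Rightarrow\mathrm{Sine}_\beta.\tag{1}$$

For $e=uv$ let $b_\pm=\delta_u\pm\omega_{vu}\delta_v$ and
$$H_e(t)=\tfrac12\tan\tfrac t2\;b_+b_+^*-\tfrac12\cot\tfrac t2\;b_-b_-^*.\tag{2}$$
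On $\{u,v\}$ this matrix has diagonal entries $-\cot t$ and $uv$ entry $\omega_{uv}/\sin t$. There it satisfies $\operatorname{Im}H_e(t)\ge\tanh(\frac12\operatorname{Im}t)$ for $t\in\mathbb C_+$, and $H_e(i\infty)=i$.

We have $\sum_eH_e(\theta_e)=i\iota^*(1-W)(1+W)^{-1}\iota$. If $\sum_eH_ef=q$, then $\psi=(1+W)^{-1}\iota f$ satisfies $(1-U)\psi=-i\iota D^{-1}q$. Therefore
$$-\Big(\sum_eH_e\Big)^{-1}=iD^{-1}\iota^*(1+W)(1-U)^{-1}\iota D^{-1}.\tag{3}$$
In particular, along $\theta+za$, all poles of this matrix belong to $\mathcal P_\theta$.

## 3. Basic estimates

We will need to delete a few vertices, so we allow slightly more general models. An *admissible sequence* consists of:

* graphs with $(1+o(1))n$ vertices satisfying (A1), with phases $\omega$ that are real if $\beta=1$;
* positive numbers $a_e\asymp n^{-2}$ with $\sum a_e\to\pi$;
* real potentials $w$ with $w_u=o_P(1)$ at a uniform vertex $u$.

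For such a sequence put
$$H(z)=\operatorname{diag}(w)+\frac1n\sum_eH_e(\theta_e+za_e),\qquad\rho_v=\frac{\deg v}n.$$
Sections 3–5 concern arbitrary admissible sequences. By a diagonal argument, their conclusions are uniform over sequences with the same constants. They extend, by conditioning, to random models that are independent of $\theta$ and admissible in probability.

**Lemma 2.** *Let $A=B+n^{-1}\sum_{e\in E'}H_e(\theta_e+za_e)$, where $B$ is deterministic, $\operatorname{Im}B\ge0$, $\operatorname{Im}z\ge0$, and each vertex meets at least $cn$ edges of $E'$. Put $G=-A^{-1}$. For deterministic unit vectors $x,y$,*
$$\mathbb P(|x^*Gy|>t)\le C/t.\tag{4}$$
*If $G'$ corresponds to another such matrix $B'$, then*
$$\mathbb E|x^*(G'-G)y|^{2/5}\le C\sum_{u,v}|B'_{uv}-B_{uv}|^{2/5}.\tag{5}$$

*Proof.* Suppose $F$ is holomorphic in the variables $e^{i\theta_e}$ in the unit polydisc, with $\operatorname{Im}F\ge0$. Write $F^\infty$ for its value at the origin. The mean value property gives
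$$\mathbb E\frac1{F+it}=\frac1{F^\infty+it}\qquad(t>0).\tag{6}$$
The real part of $F/(F+it)$ is nonnegative, and it is at least $1/2$ when $|F|\ge t$. Hence
$$\mathbb P(|F|\ge t)\le2|F^\infty|/t.\tag{7}$$
Apply this to $F=x^*Gx$. Since $\operatorname{Im}A^\infty\ge c$, we have $\|G^\infty\|\le1/c$, and polarization gives (4). Finally, (5) follows from $G'-G=G'(B'-B)G$, subadditivity of $t^{2/5}$, Cauchy–Schwarz and (4). ∎

We often apply Lemma 2 after conditioning on some edges and including them in $B$.

Put $s_e=-n\tan\theta_e$ and $\sigma_e=\operatorname{sign}\cos\theta_e$. These variables are independent, the sign is uniform, and $s_e$ has density $(1+o(1))/(\pi n)$ on bounded sets. Call $e$ *$R$-strong* if $|s_e|\le R$, and *$R$-weak* otherwise. For $s_e$ in a compact subset of $\mathbb R\setminus\{0\}$ and $|z|\le\log n$, formula (2) gives
$$n^{-1}H_e(\theta_e+za_e)=s_e^{-1}b_eb_e^*+o(1),\qquad b_e=\delta_u-\sigma_e\omega_{vu}\delta_v.\tag{8}$$

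Suppose the edges at a vertex are conditioned to be $R$-weak. Then their $\cot\theta_e$ are independent Cauchy variables truncated at $n/R$. For $n\ge R$, a second moment computation for these edges gives
$$\frac1n\sum_e\cot\theta_e=O_P(R^{-1/2}),\qquad\frac1{n^2}\sum_e\sin^{-2}\theta_e=O_P(R^{-1}).\tag{9}$$
On weak edges, for $|z|\le\log n$, we also have
$$\|H_e(\theta_e+za_e)-H_e(\theta_e)\|\le C|z|n^{-2}\sin^{-2}\theta_e.\tag{10}$$

Finally, let $\Xi=(\xi_1,\dots,\xi_m)$ be a $V\times m$ matrix, independent of $\theta$, with independent centered Gaussian entries and $\mathbb E|\xi_a(v)|^2=\rho_v/n$. The entries are real for $\beta=1$ and circular complex for $\beta=2$.

## 4. Delocalization

We consider two kinds of damping:

* **(I)** $A=H(iK)$, with $K=K_n\to\infty$ and $K\le\log n$;
* **(II)** $A=H(0)+i\Xi\Xi^*$, with $m=m_n\to\infty$ and $m\le\log n$.

Put $G=-A^{-1}$ and $y_v=\operatorname{Im}G_{vv}$, which is positive almost surely. Recall that
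$$\operatorname{Im}G=G^*(\operatorname{Im}A)G=G(\operatorname{Im}A)G^*.\tag{11}$$
For a uniform vertex $u$, we have $|(A^\infty-i\rho_u)\delta_u|=o_P(1)$, so $G^\infty_{uu}=i/\rho_u+o_P(1)$. By (7), both $G_{uu}$ and $-1/G_{uu}$ are tight.

**Proposition 3.** *Let $u,v$ be independent uniform vertices. In both cases,*
$$|G_{uv}|+|G_{vu}|=o_P(\sqrt{y_u}),\qquad 1/y_u=O_P(1).\tag{12}$$
*In case (I), $y_u$ is uniformly integrable and $n^{-1}\sum_v\rho_vy_v\to1$ in probability.*

*Proof.* **Step 1: off-diagonal entries.**

In case (II), let $G'$ be the Green function with $\xi_1$ omitted. The resolvent identity gives
$$G_{uv}=G'_{uv}+i(G\xi_1)_u(\xi_1^*G')_v,\qquad(G'\xi_1)_u=(G\xi_1)_u(1-i\xi_1^*G'\xi_1).$$
Given $G'$ and $u$, the variable $(G'\xi_1)_u$ is Gaussian with variance comparable to $n^{-1}\sum_x|G'_{ux}|^2$. Thus $G'_{uv}=O_P(|(G'\xi_1)_u|)$. By (4), $G_{uv}=O_P(|(G\xi_1)_u|)$. Since $y_u=\sum_a|(G\xi_a)_u|^2$, exchangeability gives $\mathbb E[|(G\xi_1)_u|^2/y_u]=1/m$. The entry $G_{vu}$ is treated in the same way.

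In case (I), an edge with $s_e\in[1,2]$ contributes at least $c(K/n)b_eb_e^*$ to $\operatorname{Im}A$. By (11),
$$\sum_e1_{s_e\in[1,2]}\frac{|b_e^*G\delta_u|^2+|\delta_u^*Gb_e|^2}{y_u}\le\frac{Cn}K.$$
Choose a uniform edge $e=vv'$. Define $G^\sigma$ by resetting $s_e$ to a random value in $[1,2]$ and $\sigma_e$ to $\sigma$. Let $b^\sigma$ be the corresponding vector in (8). Taking expectations in the last inequality shows that
$$|(b^\sigma)^*G^\sigma\delta_u|^2+|\delta_u^*G^\sigma b^\sigma|^2=O_P(y_u^\sigma/K).$$

Let $d=|G_{uv}|+|G_{uv'}|+|G_{vu}|+|G_{v'u}|$. The perturbation $P=s_e^{-1}b^\sigma(b^\sigma)^*+o_P(1)$ is supported on $\{v,v'\}$, and
$$G^\sigma-G=GPG^\sigma=G^\sigma PG=G(P+PG^\sigma P)G.\tag{13}$$
By (4), this gives $y_u^\sigma\le y_u+O_P(d^2)$ and
$$(b^\sigma)^*G\delta_u=O_P\big(|(b^\sigma)^*G^\sigma\delta_u|\big)+o_P(d),$$
and similarly for rows. Using both signs, we obtain $d^2=O_P((y_u+d^2)/K)+o_P(d^2)$. Hence $d^2=o_P(y_u)$. An endpoint of a uniform edge has a law comparable to the uniform law, so the first claim in (12) follows.

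**Step 2: the cavity equation.**

Fix $R$. Let $uv_1,\dots,uv_N$ be the $R$-strong edges at $u$, with parameters $s_j,\sigma_j$. Resample them conditionally on being weak, and mark the resulting objects with $\circ$.

Given $u$, the matrix $A^\circ$ is independent of $(v_j,s_j,\sigma_j)_j$. The law of $\theta^\circ$ has density at most $C_R$, and $N$ is tight. So Step 1 applies to $G^\circ$ on the set $\star=\{u,v_1,\dots,v_N\}$:
$$G^\circ_\star=\operatorname{diag}(g_0,\dots,g_N)+o_P(1),$$
where the diagonal entries $g_j$ and their inverses are tight. Also, $P=A-A^\circ$ is supported on $\star$ and equals $\sum_js_j^{-1}b_jb_j^*+o_P(1)$.

Put $\tau_0=-1/g_0$ and $\tau_j=1/(s_j-g_j)$. These are tight, because $s_j$ has bounded density and is independent of $g_j$. Inverting $G_\star^{-1}=(G^\circ_\star)^{-1}-P$ gives
$$-1/G_{uu}=\Sigma+o_P(1),\qquad\Sigma=\sum_{j=0}^N\tau_j.\tag{14}$$
The same inversion shows that $G_\star$ is tight, since $G_{uu}$ is. As in (13), Step 1 then gives, for an independent uniform vertex $x$,
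$$G_{xx}-G^\circ_{xx}=o_P(y_x^\circ).\tag{15}$$

Moreover, $\tau_0\to0$ in probability as $n\to\infty$ and then $R\to\infty$. Indeed, the Schur formula reads $\tau_0=A^\circ_{uu}+A^\circ_{u\cdot}\widehat GA^\circ_{\cdot u}$, where $\widehat G$ is the Green function of the minor. By (9) and (10), the diagonal entry and the norms of the row and column tend to zero. Now apply (4) to the minor, conditionally on $\Xi$ and the edges at $u$.

We also need a lower bound for $y_u$ with a small *relative* error. Write $f=G\delta_u=G^\circ c$, where $c=\delta_u+Pf$ is supported on $\star$. The inversion above gives
$$c=-G_{uu}\big(\tau_0,\ \sigma_1\omega_{v_1u}\tau_1,\dots,\sigma_N\omega_{v_Nu}\tau_N\big)+o_P(1).$$
For fixed $R$ the coordinates of the main term have tight inverses, so the error is relatively small in each coordinate. By (11),
$$y_u=c^*(\operatorname{Im}G^\circ)c+f^*(\operatorname{Im}P)f.$$
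The last term vanishes in case (II). In case (I) its negative part is $O_P(Kn^{-3})$ by (10). This is negligible, since (11) gives $y_v^\circ\ge C^{-1}Kn^{-2}|G^\circ_{vv}|^2$.

A sum of vectors with independent random signs is at least as long as its longest term with probability at least $1/2$. This remains true if one sign is fixed. Apply it to $(\operatorname{Im}G^\circ)^{1/2}c$. We obtain an event of conditional probability at least $1/2$, given everything except the signs $\sigma_j$, on which
$$y_u\ge\tfrac12|\Sigma|^{-2}\max_{j\ge1}|\tau_j|^2y^\circ_{v_j},\tag{16}$$
apart from an event of probability $o(1)$.

**Step 3: subsequential limits.**

Let $\nu_n=n^{-1}\sum_{v\sim u}\delta_{G_{vv}}$, and let $\bar\nu_n$ be the empirical law of $\rho_vG_{vv}$ over all vertices. Pass to a subsequence along which
$$(G_{uu},\nu_n,\bar\nu_n)\Rightarrow(g,\nu,\bar\nu),$$
and let $\rho$ be the mass of $\nu$. By (14) and (15), conditionally on $(\nu,\bar\nu)$, the variable $-1/g$ is the limit in law, as $R\to\infty$, of
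$$\sum_{|s_j|\le R}\frac1{s_j-g_j}.\tag{17}$$
Here $(s_j,g_j)$ is a Poisson process of intensity $\pi^{-1}ds\otimes\nu$.

For $t>0$, $\operatorname{Im}\zeta\ge0$ and $|\zeta|\le\sqrt R$, deformation to the lower semicircle gives
$$\frac1\pi\int_{-R}^R\big(e^{it/(s-\zeta)}-1\big)\,ds=-t+o(1).$$
For the remaining $\zeta$ the integral is $O(\log R)$, while $\mathbb E\nu(|\zeta|>\sqrt R)=O(R^{-1/2})$ by (4). Hence
$$\mathbb E[e^{-it/g}\mid\nu,\bar\nu]=e^{-\rho t}.$$

Suppose $\nu(\mathbb C_+)>0$, and choose a compact subset of $\mathbb C_+$ of positive mass. Among the points with $g_j$ in this set, the smallest $|s_j|$ is an exponential variable $s_*$. All terms in (17) have nonnegative imaginary part, so $\operatorname{Im}(-1/g)$ stochastically dominates a positive multiple of $1/(1+s_*^2)$. This justifies Fubini's theorem in $g=i\int_0^\infty e^{-it/g}dt$. Thus
$$\nu(\mathbb C_+)>0\quad\Longrightarrow\quad\operatorname{Im}g>0\ \text{ and }\ \mathbb E[\rho g\mid\nu,\bar\nu]=i.\tag{18}$$

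**Step 4: the limit is not real.**

Let $q=\mathbb P(\bar\nu(\mathbb C_+)=0)$. We show that $q=0$.

First take a homogeneous Poisson process $(t_j)$ on $\mathbb R$. Its principal value sum $\mathcal C=\sum1/t_j$ is a Cauchy variable. Let
$$N_*=\#\{j:|1/t_j|>4|\mathcal C|\}.$$
The law of $N_*$ does not depend on the intensity. At intensity $1/\pi$, Mecke's formula gives
$$\mathbb EN_*=\int\mathbb P\big(|1+t\mathcal C|<\tfrac14\big)\frac{dt}\pi=\mathbb E\frac1{2\pi|\mathcal C|}=\infty.$$
Therefore the continuous increasing function $\varphi(\alpha)=\mathbb E[1-(1-\alpha)^{N_*}]$ satisfies
$$\varphi(\alpha)/\alpha\to\infty\qquad(\alpha\downarrow0).\tag{19}$$

Let $\mathcal B_n=\{\int\min(1,\operatorname{Im}\zeta)\,d\bar\nu_n\le\epsilon_n\}$. Choose $\epsilon_n\to0$ so slowly that $\mathbb P(\mathcal B_n)\to q$ and $\mathbb P(\mathcal B_n\triangle\mathcal B_n^\circ)\to0$ for every integer $R$. This is possible by (15).

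Fix a small $p>0$. Let $Y_p$ be the $\lceil p|V|\rceil$-th largest of the $y_v$. Choose a set of $\lceil p|V|\rceil$ vertices with the largest values, and let $\alpha_n$ be the fraction of neighbors of $u$ in this set. Then
$$\alpha_n\le2p/\kappa,\qquad\mathbb E[\alpha_n\mid A]\ge\kappa p/2.$$
By (15), with probability tending to one, $Y_{3p}\le2Y^\circ_{2p}$ and $Y^\circ_{2p}\le2Y_p$. Call $v$ *marked* if $y_v^\circ\ge Y^\circ_{2p}/4$. The marks depend only on $A^\circ$. By (15), the fraction of marked neighbors of $u$ is at least $\alpha_n-o_P(1)$.

On $\mathcal B_n^\circ$ the $g_j$ are asymptotically real. Real shifts preserve Lebesgue measure. So, as $n\to\infty$ and then $R\to\infty$, the points $1/\tau_j=s_j-g_j$ become a homogeneous Poisson process with independent marks. Jointly, $\Sigma$ becomes the principal value sum of the $\tau_j$. This follows from the computation in Step 3, with the exponent modified on a bounded set of values of $s-\zeta$.

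Consequently, the event
$$\mathcal B_n^\circ\cap\{\text{some marked }v_j\text{ has }|\tau_j|>4|\Sigma|\}$$
has probability at least $\mathbb E[1_{\mathcal B_n}\varphi(\alpha_n)]-o(1)$ in this iterated limit. The event does not involve the signs. On it, (16) implies $y_u>2Y^\circ_{2p}\ge Y_{3p}$. But $\mathbb P(y_u>Y_{3p}\mid A)\le3p$. Therefore
$$3pq\ge\frac{\kappa pq}4\inf_{0<\alpha\le2p/\kappa}\frac{\varphi(\alpha)}\alpha.$$
For small $p$, (19) forces $q=0$.

**Step 5: conclusion.**

The random walk with $2+\mathrm{Bin}(r,\frac12)$ steps has kernel $\widetilde{\mathsf P}=\mathsf P(\frac{1+\mathsf P}2)^r\mathsf P$. Define $\widetilde{\mathsf P}^{(2)}$ in the same way. The rows and columns of $\mathsf P$ and $\mathsf P^{(2)}$ have norm $O(n^{-1/2})$. Thus (A1) gives
$$\Big|\widetilde{\mathsf P}_{uv}-\frac{\deg v}{2|E|}\Big|\le\frac Cn(1-\kappa/2)^r.\tag{20}$$
Under (A3) with $\beta=2$, the same bound holds for $|\widetilde{\mathsf P}^{(2)}_{uv}|$.

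By (18), in every subsequential limit, if the diagonal entry at $u$ is real, then so is the entry at a random neighbor. This propagates along a walk of bounded length, because the walk's marginals have bounded density with respect to the uniform law. For large fixed $r$, (20) gives $\widetilde{\mathsf P}_{uv}\ge c/n$. So $\operatorname{Im}g=0$ implies $\bar\nu(\mathbb C_+)=0$.

By Step 4, $\operatorname{Im}g>0$ almost surely. This proves that $1/y_u$ is tight, and hence that $\nu(\mathbb C_+)>0$ almost surely.

Given $\bar\nu$, the law of $\rho g$ is $\bar\nu$. By (18), $\int\operatorname{Im}\zeta\,d\bar\nu=1$ almost surely. In case (I), the mean value property gives $\mathbb E\rho_uy_u=\mathbb E\rho_u\operatorname{Im}G^\infty_{uu}\to1$. Nonnegative variables that converge in law, and whose means converge to the mean of the limit, are uniformly integrable. The remaining claims follow. ∎

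**Corollary 4.** *Let $G(z)=-H(z)^{-1}$. For uniform $u$, the variable $\operatorname{Im}G_{uu}(i)$ is uniformly integrable. As $n\to\infty$ and then $K\to\infty$, in probability,*
$$\frac1n\sum_v\rho_v\operatorname{Im}G_{vv}(iK)\to1,\qquad\frac1n\|\operatorname{Im}G(iK)\|_{HS}\to0.\tag{21}$$

*Proof.* Proposition 3 holds for arbitrarily slow $K_n\to\infty$. It gives (21) after truncation, using $|(\operatorname{Im}G)_{uv}|^2\le y_uy_v$.

Write $y(z)=\operatorname{Im}G_{uu}(z)$. Suppose that $\mathbb E[y(i);\,y(i)>T_n]\ge\epsilon$ along a subsequence, with $T_n\to\infty$. Take $K=\min(\sqrt{T_n},\log n)$.

The value $y(iK)$ is the Poisson integral of $y(x+i)$, with at least half the weight on $|x|\le K$. For these $x$, Harnack's inequality gives $y(iK)\ge y(x+i)/(CK)$. The law of $y(x+i)$ does not depend on $x$. Hence
$$\mathbb E[y(iK);\,y(iK)>T_n/(CK)]\ge\epsilon/2,$$
which contradicts Proposition 3. ∎

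## 5. Closing an open graph with a circular ensemble

Let $m=m_n\to\infty$ with $m\le\log n$. Define
$$X(z)=-\Xi^*H(z)^{-1}\Xi,\qquad S=(1+iX)(1-iX)^{-1},\qquad Q(x)=-iS(x)^*S'(x).$$
The scattering matrix $S$ is meromorphic, and it is analytic and unitary on $\mathbb R$. It is symmetric when $\beta=1$. The law of the time-delay matrix $Q(x)$ does not depend on $x\in\mathbb R$.

**Proposition 5.** $\ \mathbb E|\operatorname{Tr}Q(0)-2\pi|+\mathbb E\|Q(0)\|_{HS}\to0.$

*Proof.* Let $A,G$ be as in case (II). Then $G\Xi=-H(0)^{-1}\Xi(1-iX(0))^{-1}$. Differentiation gives
$$Q(0)=\sum_ea_eQ_e,\qquad Q_e=-iS^*\partial_{\theta_e}S=\frac2n\,\Xi^*G^*H_e'(\theta_e)G\Xi\ge0.$$
Also $\det S=\overline{\det A}/\det A$. By (2), $t\det A$ is a polynomial of degree at most two in $t=\tan(\theta_e/2)$. So $\arg\det S$ increases by at most $4\pi$ as $\theta_e$ goes around the circle. It follows that $\mathbb E\operatorname{Tr}Q_e\le2$ and
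$$\mathbb E\operatorname{Tr}Q(0)\le2\pi+o(1).\tag{22}$$

Fix $R$ and put
$$\widetilde Q=\sum_ea_e1_{|s_e|\le R}\min\Big(1,\frac{Rn}{\operatorname{Tr}Q_e}\Big)Q_e\le Q(0).$$
In the second moments below, pairs of equal or adjacent edges contribute $O_R(1/n)$.

For the other pairs, sample $e=uv$ and $e'$ with probabilities proportional to $a_e$ and $a_{e'}$. By Proposition 3, the restriction of $G$ to the four endpoints is asymptotically diagonal, with diagonal entries tight in $\mathbb C_+$. Put $\zeta=G_{uu}+G_{vv}$.

Now resample both edges conditionally on being strong. By (8), the new restriction of $G$ is asymptotically block diagonal, with one block for each edge. Moreover, $b_e^*Gb_e$ becomes $s_e\zeta/(s_e-\zeta)+o_P(1)$. Use $n^{-2}H_e'=s_e^{-2}b_eb_e^*+o_P(1)$ and $G\Xi\Xi^*G^*=\operatorname{Im}G$. After resampling, we obtain
$$\frac{\operatorname{Tr}Q_e}n=\frac{2\operatorname{Im}\zeta}{|s_e-\zeta|^2}+o_P(1),\qquad\frac{\operatorname{Tr}Q_eQ_{e'}}{n^2}=o_P(1).$$

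The function
$$\psi_R(\zeta)=\frac1\pi\int_{-R}^R\min\Big(R,\frac{2\operatorname{Im}\zeta}{|s-\zeta|^2}\Big)ds$$
is at most $2$, and it tends to $2$ locally uniformly on $\mathbb C_+$. Integrating over $s_e$ and $s_{e'}$, bounded convergence gives
$$\mathbb E\operatorname{Tr}\widetilde Q=\pi\mathbb E\psi_R(\zeta)+o(1),\qquad\mathbb E(\operatorname{Tr}\widetilde Q)^2\le4\pi^2+o(1),\qquad\mathbb E\|\widetilde Q\|_{HS}^2=o(1).$$
Let $R\to\infty$ after $n\to\infty$. Then $\operatorname{Tr}\widetilde Q\to2\pi$ in $L^2$. By (22), the nonnegative matrix $Q(0)-\widetilde Q$ has expected trace tending to zero. ∎

Let $\Lambda=\operatorname{diag}(\lambda_a)$, where $\lambda_a=\tan(\phi_a/2)$ and the $\phi_a$ are the eigenangles of an independent $m\times m$ COE or CUE matrix. Define the Herglotz function
$$\Phi(z)=-\frac\pi m\operatorname{Tr}\big[(1+\Lambda^2)(X(z)+\Lambda)^{-1}\big].\tag{23}$$
Let $\mu_\Phi$ be its Herglotz measure, normalized so that a pole $c/(x-z)$ gives the atom $c\delta_x$.

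**Proposition 6.** $\ \mu_\Phi\Rightarrow\mathrm{Sine}_\beta$.

*Proof.* The law of the function $X$ is invariant under orthogonal ($\beta=1$) or unitary ($\beta=2$) conjugation. We may therefore conjugate $\Lambda$ by an independent Haar matrix. Then $\Omega=(1+i\Lambda)(1-i\Lambda)^{-1}$ is a COE or CUE matrix independent of $S$. We have
$$i(1+\Omega S)(1-\Omega S)^{-1}=-(1-i\Lambda)^{-1}(1-\Lambda X)(X+\Lambda)^{-1}(1-i\Lambda).$$
Taking traces shows that, up to a real additive constant,
$$\Phi=\frac{i\pi}m\operatorname{Tr}(1+\Omega S)(1-\Omega S)^{-1}.$$

List the analytic eigenangle branches of $\Omega S(x)$, including all their translates by $2\pi\mathbb Z$, as $2\pi p_j(x)/m$. Then
$$\mu_\Phi=\sum_j\sum_{x:\,p_j(x)=0}\frac{\delta_x}{p_j'(x)},\qquad p_j'=\frac m{2\pi}\psi_j^*Q\psi_j\ge0,$$
where $\psi_j$ is the corresponding unit eigenvector.

Fix $x$ and condition on $S$. For $\beta=2$, the matrix $\Omega S(x)$ is Haar distributed. For $\beta=1$, write $S(x)=BB^T$ with $B$ unitary. Then $\Omega S(x)$ is conjugate, by $B^T$, to the COE matrix $B^T\Omega B$.

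In both cases the $p_j(x)$ form the rescaled circular ensemble, which has intensity one. Up to a fixed unitary, each eigenvector is uniform on the real or complex sphere, independently of the eigenvalues. So $m\psi_j^*Q\psi_j$ has mean $\operatorname{Tr}Q$ and variance at most $2\|Q\|_{HS}^2$. Proposition 5 gives, for every fixed $M\ge1$,
$$\mathbb E\sum_j\int_{-M}^M1_{|p_j(x)|\le4M}\,|p_j'(x)-1|\,dx\to0.\tag{24}$$

Thus every branch meeting the square $[-M,M]^2$ satisfies $p_j(x)=p_j(0)+x+o_P(1)$, uniformly over these branches and over $|x|\le M$. The zeros are therefore asymptotically the points $-p_j(0)$, which converge to $\mathrm{Sine}_\beta$.

It remains to check the weights. The law of $\Omega$ is invariant under multiplication by a phase. Hence
$$\mathbb E\sum_j\sum_{|x|\le M:\,p_j(x)=t}|1/p_j'(x)-1|$$
does not depend on $t$. Integrate over $t\in[0,1]$ and change variables. The result is bounded by (24), so the weights tend to one. ∎

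## 6. Planting the circular ensemble in the graph

Return to the original graph. Write
$$\mathbf H(z)=n^{-1}\sum_eH_e(\theta_e+za_e),\qquad\mathbf G=-\mathbf H^{-1},\qquad\bar\rho=2|E|/n^2.$$
Fix $m$ and $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_m)$. We use parameters $R,\varepsilon,r$ and an even integer $J$, and put $J'=J/\bar\rho$. Limits are taken in the order
$$n\to\infty,\quad R\to\infty,\quad\varepsilon\to0,\quad r\to\infty,\quad J\to\infty.\tag{25}$$

The *planted law* of $\theta$ is defined in four steps.

1. Choose independent uniform *centers* $u_1,\dots,u_m$. From each center run $J$ independent random walks, called *legs*, each with $2+\mathrm{Bin}(r,\frac12)$ steps. Condition on there being no repeated vertex other than the common starting points. This event has probability $1-O(1/n)$. The result is a forest $\mathsf F$ with leaves $v_{aj}$. Let $I$ be its set of non-leaf vertices.
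2. Give all edges meeting $I$ independent $R$-weak phases. For $v\notin I$, record $w_v=-n^{-1}\sum_{x\in I,\,x\sim v}\cot\theta_{xv}$.
3. Overwrite the phases on $\mathsf F$ as follows. Put $c_{aj}=(-1)^j$ for $j<J$, and $c_{aJ}=1+\varepsilon J'\lambda_a$. If leg $(a,j)$ has $l$ edges, give each of them, independently, a uniform sign $\sigma_e$ and a value $s_e$ uniform within $1/R$ of $1/(\varepsilon lc_{aj})$.
4. Give all remaining edges independent uniform phases.

**Lemma 7.** *For fixed parameters, the planted law of $\theta$ and the uniform law have total variation distance $o(1)$ as $n\to\infty$.*

*Proof.* Given $\mathsf F$, the density $D_{\mathsf F}$ is a product over edges. Its factors are $O(n)$ on $\mathsf F$, at most $1+O(1/n)$ on the other $O(n)$ edges meeting $I$, and $1$ elsewhere.

Let $\mathsf F'$ be an independent copy. If the two forests are vertex-disjoint, only $O(1)$ edges are constrained by both, and $\int D_{\mathsf F}D_{\mathsf F'}=1+O(1/n)$.

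Otherwise, suppose they share $k$ edges. Then $\int D_{\mathsf F}D_{\mathsf F'}=O(n^k)$. Their intersection is a nonempty forest, so they share at least $k+1$ vertices. By the degree bound, this has probability $O(n^{-k-1})$. Thus the averaged density has second moment $1+O(1/n)$. ∎

The graph on $O=V\setminus I$, with potential $w$, is admissible in probability. Indeed, deleting $o(n)$ vertices preserves (A1) with $\kappa/2$, by interlacing and because the degrees change by factors $1+o(1)$. Let $G(z)=-H(z)^{-1}$ be the Green function of this *base model*.

Let $\gamma_{aj}$ be the product of the factors $\sigma_{xx'}\omega_{x'x}$ over the steps $x\to x'$ of leg $(a,j)$. Define
$$\eta_{aj}=(-1)^{j+1}\gamma_{aj}\delta_{v_{aj}},\qquad h_a=\frac1{\sqrt{J'}}\sum_j\eta_{aj},\qquad X^h(z)=h^*G(z)h,$$
where $h=(h_1,\dots,h_m)$. Let $\mathbf G_{\rm c}$ be the restriction of $\mathbf G$ to the centers.

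**Lemma 8.** *For each $z\in\mathbb C_+$, under the planted law and in the limit (25),*
$$-\big(\varepsilon^2J'\,\mathbf G_{\rm c}(z)\big)^{-1}=X^h(z)+\Lambda+o_P(1).$$

*Proof.* Put $\widehat G=-(\mathbf H_{OO})^{-1}$. Let $B$ and $C$ be the $I\times I$ and $O\times I$ blocks of the matrix $\sum_{e\in\mathsf F}lc_{aj}b_eb_e^*$, where $l$ and $c_{aj}$ belong to the leg containing $e$. By (8)–(10) and (4), the Schur complement of $\mathbf H$ on $I$ is
$$\mathbf H_{II}+\mathbf H_{IO}\widehat G\,\mathbf H_{OI}=\varepsilon B+\varepsilon^2C^*\widehat GC+\text{error}.\tag{26}$$
The error tends to zero in probability as $n\to\infty$ and then $R\to\infty$.

The difference $\mathbf H_{OO}(z)-H(z)$ is diagonal and has two sources. The first is the $z$-dependence of the weak edges. By (10) and $\mathbb E|\sin\theta_e|^{-4/5}<\infty$, its expected contribution to the right side of (5) is $O(n\cdot n^{-6/5})$. The second is the overwriting of the edges at the leaves, which changes $mJ$ entries by $O(\varepsilon)+o_P(1)$. Hence $C^*(\widehat G-G)C\to0$ in probability once $\varepsilon\to0$.

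It remains to eliminate the interior vertices of the legs. On these vertices $B$ is a direct sum of nonzero multiples of Dirichlet path Laplacians, up to a gauge transformation. Its inverse there is bounded as $\varepsilon\to0$.

Let $f_a$ be the $B$-harmonic extension of $\delta_{u_a}$ from the centers to $I$. At step $t$ of a leg of length $l$ from $u_a$, it equals $1-t/l$ times the product of the first $t$ phase factors. With $f=(f_1,\dots,f_m)$, we get
$$f^*Bf=\operatorname{diag}\Big(\sum_jc_{aj}\Big)=\varepsilon J'\Lambda,\qquad Cf=\sqrt{J'}\,h+O(\varepsilon).$$
The Schur complement on the centers of the main term in (26) is therefore
$$\varepsilon f^*Bf+\varepsilon^2f^*C^*\widehat GCf+O_P(\varepsilon^3)=\varepsilon^2J'\big(\Lambda+X^h+o_P(1)\big).\qquad∎$$

Let $X^\Xi(z)=\Xi^*G(z)\Xi$, where $\Xi$ is the Gaussian matrix of §3 for the base model.

**Lemma 9.** *For any finite set of points $z\in\mathbb C_+$, the Prokhorov distance between the joint laws of $(X^h(z))_z$ and $(X^\Xi(z))_z$ tends to zero in the limit (25).*

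*Proof.* Condition on $w$ and on the legs without their last steps. Up to an error $O(1/n)$ in total variation, the $\eta_{aj}$ are then independent of each other and of $G$. They are symmetric, with diagonal covariances bounded by $C/n$.

**Step 1.** Fix $K$ and put $M=G(z)-\operatorname{Re}G(iK)$. We compare $h^*Mh$ with $\Xi^*M\Xi$, jointly over the given points $z$ and the point $z=iK$.

Let $Y=\operatorname{Im}G(i)$. The Herglotz representation gives
$$|x^*Mx'|^2\le C_{z,K}(x^*Yx)(x'^*Yx').\tag{27}$$
The mean value property gives $\mathbb EY\le C$. Set to zero the rows and columns of $M$ for which $Y_{vv}>T$. By (27), for all the random vectors considered here, this changes the quadratic forms in $L^1$ by at most
$$C\Big(n^{-1}\sum_v\mathbb E[Y_{vv};\,Y_{vv}>T]\Big)^{1/2}.$$
By Corollary 4 this is small for large $T$, uniformly in $R,r,J$. We may therefore condition on $M$ and assume that its entries are bounded.

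Replace the $\eta_{aj}$, one at a time, by Gaussian vectors with the same real covariance. The diagonal part $J'^{-1}\sum_j\eta_{aj}^*M\eta_{aj}$ keeps its mean, and it has variance $O(1/J)$ both before and after the replacements.

The remaining part is real-affine in each $\eta_{aj}$. Its linear term has third absolute moment $O(J^{-3/2})$. This holds because the other vectors are independent and symmetric, and $\mathbb E|\eta^*M\eta'|^4\le C$ for independent vectors of either type. By Taylor's formula, the $mJ$ replacements change the expectation of a smooth compactly supported test function by $O(J^{-1/2})$. This is Lindeberg's argument.

The resulting Gaussian vector $\xi_a'$ has independent coordinates. Its conditional moments $\mathbb E|\xi_a'(v)|^2$ and $\mathbb E\xi_a'(v)^2$ are averages over the $J$ legs of terms of size $O(1/n)$. Up to negligible errors, these terms are independent given $u_a$, with means
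$$\bar\rho\,\widetilde{\mathsf P}_{u_av}\qquad\text{and}\qquad\bar\rho\,\overline{\widetilde{\mathsf P}^{(2)}_{u_av}}.$$
By (20) and its magnetic version, the two moments differ from those of $\xi_a(v)$ by an amount whose expected sum over $v$ is
$$O\big(J^{-1/2}+(1-\kappa/2)^r\big)+o(1).$$
This is where (A3) selects the symmetry class: $\xi_a'$ is real for $\beta=1$ and asymptotically circular for $\beta=2$.

Couple $\xi_a'$ and $\xi_a$ coordinatewise through the square roots of their $2\times2$ covariance matrices. Then $\mathbb E|\xi_a'-\xi_a|^2\to0$, and the coupling is conditionally independent of $G$. Now (27) and $\mathbb EY\le C$ complete the comparison.

**Step 2.** It remains to show that $\operatorname{Re}X^h(iK)$ and $\operatorname{Re}X^\Xi(iK)$ tend to zero when $K\to\infty$ after (25).

By (21) and the variance formula for Gaussian quadratic forms, $\operatorname{Im}X^\Xi(iK)\to1$ in probability. By Step 1, the same holds for $X^h$. We have $G^\infty=-\operatorname{diag}(w_v+i\rho_v)^{-1}$. The law of large numbers and (20) show that both $\Xi^*G^\infty\Xi$ and $h^*G^\infty h$ tend to $i$.

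Take $F=x^*X(iK)x$, for a fixed unit vector $x\in\mathbb C^m$ and either choice of $X$. Apply (6) with $t=1$, conditionally on $h$ or $\Xi$. Taking imaginary parts gives
$$\mathbb E\frac{1+\operatorname{Im}F}{(\operatorname{Re}F)^2+(1+\operatorname{Im}F)^2}\to\frac12.$$
Since $\operatorname{Im}F\to1$ in probability, this forces $\operatorname{Re}F\to0$ in probability. Polarization finishes the proof. ∎

## 7. Proof of the theorem

Choose $\Lambda$ randomly, as in §5, and plant it. Define
$$\Psi(z)=\frac{\pi\varepsilon^2J'}m\operatorname{Tr}\big[(1+\Lambda^2)\mathbf G_{\rm c}(z)\big].$$
This is a meromorphic Herglotz function, real on $\mathbb R$. By (3),
$$\operatorname{supp}\mu_\Psi\subseteq\operatorname{supp}\mathcal P_\theta.\tag{28}$$

Let $\Phi$ be the function (23) for the base model. For fixed $m$ and $\Lambda$, both $X^\Xi(z)$ and $-(X^\Xi(z)+\Lambda)^{-1}$ are tight by (7), since $\Xi^*G^\infty\Xi\to i$. Lemmas 8 and 9 therefore show that $\Psi$ and $\Phi$ have asymptotically the same finite-dimensional distributions in the limit (25).

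Convergence of Herglotz functions on a countable dense set implies vague convergence of their measures. So the distance between the laws of $\mu_\Psi$ and $\mu_\Phi$ also tends to zero. By bounded convergence, this statement and Lemma 7 remain true after averaging over $\Lambda$.

For each $m$, choose $J,r,\varepsilon,R$ so that this distance is at most $1/m$ for all large $n$. Then let $m=m_n\to\infty$ so slowly that:

* $m_n\le\log n$, and the distance above tends to zero;
* the total variation distance in Lemma 7 tends to zero;
* the base models remain admissible in probability.

Proposition 6 gives $\mu_\Psi\Rightarrow\mathrm{Sine}_\beta$ under the planted law.

By Lemmas 1 and 7, the pairs $(\mathcal P_\theta,\mu_\Psi)$ are tight. Let $(\mathcal P,\mathcal S)$ be a subsequential limit, so that $\mathcal S$ has law $\mathrm{Sine}_\beta$. Every atom of $\mathcal P_\theta$ has mass at least one, so the inclusion (28) passes to the limit. Since $\mathcal S$ is simple, $\mathcal S\le\mathcal P$.

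By Lemma 7, $\mathcal P$ is also the limit of $\mathcal P_\theta$ under the uniform law, along the same subsequence. For a bounded open interval $\Delta$, Fatou's lemma and Lemma 1 give
$$\mathbb E\mathcal P(\Delta)\le|\Delta|=\mathbb E\mathcal S(\Delta).$$
Hence $\mathcal P=\mathcal S$ almost surely. This proves (1), and with it the theorem. ∎

## References

[AAT] R. Abou-Chacra, P. W. Anderson, D. J. Thouless, *A selfconsistent theory of localization*, J. Phys. C 6 (1973).

[ALY] A. Aggarwal, P. Lopatto, H.-T. Yau, *GOE statistics for Lévy matrices*, arXiv:1806.07363.

[AW] M. Aizenman, S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, J. Eur. Math. Soc. 15 (2013).

[B] P. W. Brouwer, *Generalized circular ensemble of scattering matrices for a chaotic cavity with nonideal leads*, Phys. Rev. B 51 (1995).

[BG] F. Barra, P. Gaspard, *On the level spacing distribution in quantum graphs*, J. Stat. Phys. 101 (2000).

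[BGn] G. Berkolaiko, S. Gnutzmann, *Quantum graph models of quantum chaos: an introduction and some recent applications*, arXiv:2604.12690.

[BGS] O. Bohigas, M.-J. Giannoni, C. Schmit, *Characterization of chaotic quantum spectra and universality of level fluctuation laws*, Phys. Rev. Lett. 52 (1984).

[BK] G. Berkolaiko, J. P. Keating, *Two-point spectral correlations for star graphs*, J. Phys. A 32 (1999).

[GA] S. Gnutzmann, A. Altland, *Universal spectral statistics in quantum graphs*, Phys. Rev. Lett. 93 (2004).

[HHW] Y. He, J. Huang, X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[KoS] T. Kottos, U. Smilansky, *Quantum chaos on graphs*, Phys. Rev. Lett. 79 (1997); *Periodic orbit theory and spectral statistics for quantum graphs*, Ann. Phys. 274 (1999).

[KS] V. Kostrykin, R. Schrader, *Quantum wires with magnetic fluxes*, Comm. Math. Phys. 237 (2003).

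[M] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.

[MO] A. Maltsev, M. Osman, *Mesoscopic linear statistics for two ensembles of quantum graphs*, arXiv:2607.02356.

[MPS] P. A. Mello, P. Pereyra, T. H. Seligman, *Information theory and statistical nuclear reactions I*, Ann. Phys. 161 (1985).

[O] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026), github.com/openai/math.

[PW] Z. Pluhař, H. A. Weidenmüller, *Universal quantum graphs*, arXiv:1312.2349; *Quantum graphs and random-matrix theory*, arXiv:1407.1148.

[T] G. Tanner, *Unitary stochastic matrix ensembles and spectral statistics*, J. Phys. A 34 (2001).
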